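\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\Cum}{\mathsf{C}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}
\title{The limit shape of the equivariant vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}

We study a model of random stepped surfaces in which every cube interacts with every other cube. It is the \emph{equivariant vertex} of \cite{mnop1,mnop2}, the measure on plane partitions from which the Donaldson--Thomas theory of toric three-folds is built. We prove that it has a limit shape and Gaussian fluctuations, and we find both in closed form.

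\subsection{}

The measure gives a plane partition $\pi$ the weight $q^{|\pi|}\,\sw(\pi)$, where $\sw(\pi)$ is a rational function of the weights $s_1,s_2,s_3$ of a torus acting on $\C^3$. Put
$$
c=s_1+s_2+s_3\,,\qquad s_4=-c\,.
$$
In the Calabi--Yau case $c=0$ one has $\sw(\pi)=1$, and the surface is a dimer model. Its limit shape as $q\to1$ was found in \cite{CK,OR} and identified with the mirror of $\C^3$ in \cite{ORV}. See \cite{KO} for other boundaries and \cite{Ken} for fluctuations of dimers.

For $c\ne0$ the weight is nonlocal and Kasteleyn's theory does not apply. The total mass is still known \cite{mnop2}:
\begin{equation}\label{mass}
\sum_\pi q^{|\pi|}\sw(\pi)=\prod_{n>0}(1-q^n)^{-nA}\,,\qquad
A=-\frac{(s_1+s_2)(s_1+s_3)(s_2+s_3)}{s_1s_2s_3}\,.
\end{equation}
Okounkov's paper \cite{Ok} closes, in its Section 6.4, with the problem of extending the theory of limit shapes and their quantization beyond the Calabi--Yau case. The equivariant vertex is proposed there as the first test.

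\subsection{}

Since $\sw(\pi)$ is a complex number, limit theorems have to be understood in the sense of moments. The geometry dictates the observables: they are the Chern characters of the ideal sheaf, or \emph{descendents}. Equivalently, they are the moments of the points
$$
x_\square=is_1+js_2+ks_3\,,\qquad \square=(i,j,k)\in\pi\,.
$$
Let $q=e^{-\ep}$ and shrink $\pi$ by the factor $\ep$. We prove that the $n$-th cumulants of the rescaled descendents are $O(\ep^{2n-2})$, see Theorem \ref{T1}. This contains a law of large numbers and a central limit theorem.

\subsection{}

The limit shape is recorded by a logarithmic potential $G(x)=\log x+O(x^{-3})$, whose coefficients are the limiting descendents. The answer becomes simple after one passes to inverse functions. Let $X(y)$ be the inverse of $x-c\,G(x)$. Let $X_0(y)$ be the inverse of $x-c\log x$, which is a Lambert function. Then
\begin{equation}\label{main}
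X(y)=\prod_{a=1}^4\frac{\Gamma(1+s_a\,\partial_y)}{\Gamma(1-s_a\,\partial_y)}\;X_0(y)\,,
\end{equation}
see Theorem \ref{T2}. The same operator determines the covariance of the fluctuations, see Theorem \ref{T3}.

The $s_a$ are the weights of the total space of the canonical bundle of $\C^3$. So the operator in \eqref{main} is the ratio of the Gamma classes \cite{Iri} of its tangent and cotangent spaces. All results hold for the K-theoretic vertex as well, order by order in the $s_i$. There $X$ is an explicit series of hypergeometric type.

\subsection{}

As in \cite{Ok}, the limit shape comes from equations that hold before any limit is taken. We couple $\pi$ to auxiliary random Young diagrams. Averaging over $\pi$ then has exactly the effect of reflecting these diagrams. This \emph{loop equation}, Theorem \ref{T4}, determines all descendent correlation functions for all $q$. It reduces our problem to a one-dimensional one, which is solved in Section \ref{s4}.

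\subsection{}

Several ingredients are due to others. The auxiliary sums are $qq$-characters in the sense of Nekrasov \cite{Nek}. Kimura and Noshita obtain the vertex by fusing such $qq$-characters \cite{KN}, and compare the DT and stable pairs versions in \cite{KN4}. The corresponding specialization of instanton sums also appears in \cite{BM,Oka}. The loop equation is deduced from a symmetry of instanton sums proved by Arbesfeld, Kool, and Laarakker \cite{AKL}, who credit its cohomological case to Ohkawa, cf.\ \cite{Ohk}. We also use the vertex operator of Carlsson, Nekrasov, and Okounkov \cite{CNO}.

Among asymptotic results, the closest are those of Ahn \cite{Ahn} on Macdonald plane partitions, where only adjacent slices interact. Special cases of our measure on Young diagrams were studied, in various regimes, in \cite{Ver,Bor,GN}. The Lambert function was met earlier in the descendent correspondence of \cite{OOP}. I am not aware of an earlier limit theorem for the vertex with generic weights.

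We treat the vertex without legs. Other boundary conditions are discussed, but not solved, in Section \ref{s6}.

\section{The vertex and its limit shape}

\subsection{Characters}

Set $t_a=e^{\ep s_a}$ and
$$
\kappa=t_1t_2t_3=t_4^{-1}\,,\qquad M=(1-t_1)(1-t_2)\,,\qquad P=(1-t_3)\,M\,.
$$
A \emph{character} is a finite sum $\chi=\sum n_we^w$, where $n_w\in\Z$ and the weights $w$ are linear forms in the $\ep s_i$ and in auxiliary variables. We write
$$
\bar\chi=\sum n_we^{-w},\quad \rk\chi=\sum n_w\,,\quad
\la\chi,f\ra=\sum n_wf(w)\,,\quad [\chi]=\prod[w]^{n_w}.
$$
Here $[w]=w$ in cohomology and $[w]=2\sinh(w/2)$ in K-theory. The two cases will be treated together. We put $\ell(x)=\log[x]$ for $x>0$. Note that $[\bar\chi]=[\chi]$ if $\rk\chi=0$.

In asymptotic statements, every quantity is expanded into homogeneous components with respect to $s=(s_1,s_2,s_3)$, and limits are taken in each \emph{degree} separately. In cohomology the moments are already homogeneous, so for them this is ordinary convergence.

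\subsection{The measure}

For a finite plane partition $\pi\subset\Z_{\ge0}^3$ define
$$
Q_\pi=\sum_{(i,j,k)\in\pi}t_1^it_2^jt_3^k\,,\qquad I_\pi=1-PQ_\pi\,,\qquad
\sV_\pi=Q_\pi-\frac{\bar Q_\pi}{\kappa}+\frac{P\,Q_\pi\bar Q_\pi}{\kappa}\,.
$$
Thus $I_\pi$ is the character of the ideal sheaf and $\sV_\pi$ is the vertex character of \cite{mnop1}. The weight is
$$
\sw(\pi)=(-1)^{|\pi|}\,[-\sV_\pi]\,.
$$
It is symmetric in $s_1,s_2,s_3$. No weight of $\sV_\pi$ is a multiple of $c$, see \cite[Lemma 4.1]{BF}, so $\sw(\pi)$ has no pole along $c=0$.

We denote by $\mathbb E$ the normalized expectation for $q^{|\pi|}\sw(\pi)$. A priori it is a formal series in $q$. The cumulant $\Cum(f_1,\dots,f_n)$ is the coefficient of $z_1\cdots z_n$ in $\log\E\exp\sum z_if_i$. The rescaled descendents are
$$
m_k=\la I_\pi,x^k\ra\,.
$$
We have $m_0=1$ and $m_1=m_2=0$. For $k\ge3$,
$$
m_k=k(k-1)(k-2)\,s_1s_2s_3\;\ep^3\sum_{\square\in\pi}(\ep x_\square)^{k-3}+\dots\,,
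$$
where the dots are lower moments multiplied by positive powers of $\ep$.

\subsection{}

\begin{Theorem}\label{T1}
Each homogeneous component of $\Cum(m_{k_1},\dots,m_{k_n})$ is a polynomial in $s$ whose coefficients converge for $|q|<1$. For $q=e^{-\ep}$, the limit
$$
\lim_{\ep\to+0}\ \ep^{2-2n}\,\Cum(m_{k_1},\dots,m_{k_n})
$$
exists.
\end{Theorem}

In particular, the $m_k$ become deterministic. The joint moments of the variables $(m_k-\E m_k)/\ep$ converge to those of a Gaussian family.

\subsection{}

We collect the limiting means and covariances in the series
\begin{align*}
G(x)&=\lim\ \E\la I_\pi,\ell(x-\cdot\,)\ra=\sum_{k\ge0}\frac{(-1)^k}{k!}\,\ell^{(k)}(x)\,\lim\E m_k\,,\\
S(x_1,x_2)&=\lim\ \ep^{-2}\,\Cum\big(\Psi(x_1),\Psi(x_2)\big)\,,\qquad
\Psi(x)=\sum_{k\ge3}\frac{(-1)^k}{k!}\,\ell^{(k-1)}(x)\,m_k\,.
\end{align*}
Nothing is lost in this, since the derivatives of $\ell$ are linearly independent. Define $X(y)$ and $X_0(y)$, both of the form $y+O(s)$, by
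$$
X-c\,G(X)=y\,,\qquad X_0-c\,\ell(X_0)=y\,.
$$
Finally, let
$$
\Gh(\mu)=\prod_{a=1}^4\frac{\Gamma(1+s_a\mu)}{\Gamma(1-s_a\mu)}
=\exp\Big(-2\sum_{k=3,5,\dots}\frac{\zeta(k)}{k}\,\mu^k\sum_{a=1}^4s_a^k\Big)\,.
$$
In each degree, $\Gh(\partial_y)$ is a differential operator of finite order.

\begin{Theorem}\label{T2}
The limit shape is given by $X=\Gh(\partial_y)\,X_0$.
\end{Theorem}

\begin{Theorem}\label{T3}
The covariance is given, for $y_1>y_2>0$, by
\begin{multline*}
\frac{c}{s_1s_2s_3}\,S\big(X(y_1),X(y_2)\big)\\
=\ell\big(X(y_1)-X(y_2)\big)-\Gh(\partial_{y_1})\,\Gh(\partial_{y_2})\,\ell\big(X_0(y_1)-X_0(y_2)\big)\,.
\end{multline*}
\end{Theorem}

Since $G$ and $S$ are polynomial in $s$ in each degree, these formulas determine them for $c=0$ too. The three theorems are proved in Section \ref{s5}.

\subsection{Examples}

For $c=0$, Theorem \ref{T2} becomes the linear relation $G=\Gh(\partial)\,\ell$. For general $c$, in cohomology, its first terms are
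\begin{gather*}
\ep^3\,\E|\pi|\to2A\,\zeta(3)\,,\qquad
\ep^4\,\E\sum x_\square\to3Ac\,\zeta(3)\,,\\
\ep^5\,\E\sum x_\square^2\to4Ac^2\zeta(3)+2A\,(s_1^2+s_2^2+s_3^2+s_4^2)\,\zeta(5)\,.
\end{gather*}
The first term of Theorem \ref{T3} is $\ep^4\,\Cum(|\pi|,|\pi|)\to6A\,\zeta(3)$. The two statements about $|\pi|$ agree with \eqref{mass}, which our proofs do not use.

In K-theory, put $\alpha=1-c/2$. Lagrange inversion expands $X_0$ in the functions $e^{-ny/\alpha}$, on which $\Gh(\partial_y)$ acts diagonally. The result is
$$
X(y)=\frac y\alpha-\frac c\alpha\sum_{n\ge1}
\frac{\Gamma(n+nc/\alpha)}{n!\;\Gamma(1-nc/\alpha)}\,
\prod_{i=1}^3\frac{\Gamma(1-ns_i/\alpha)}{\Gamma(1+ns_i/\alpha)}\;e^{-ny/\alpha}\,.
$$

\section{The loop equation}\label{s3}

\subsection{}

For Young diagrams $\lambda,\mu\subset\Z^2_{\ge0}$ set
$$
Q_\lambda=\sum_{(i,j)\in\lambda}t_1^it_2^j\,,\qquad K_\lambda=1-MQ_\lambda\,,\qquad
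T(\lambda,\mu)=\frac{1-K_\lambda\bar K_\mu}{\bar M}\,.
$$
We recall the standard formula \cite{NY}
\begin{equation}\label{armleg}
T(\lambda,\mu)=\sum_{\square\in\lambda}t_1^{a_\lambda(\square)+1}t_2^{-l_\mu(\square)}
+\sum_{\square\in\mu}t_1^{-a_\mu(\square)}t_2^{l_\lambda(\square)+1}\,.
\end{equation}
Arms are measured along rows, which run in the first direction, and legs along columns. A \emph{random partition} will have the weight
$$
q^{|\lambda|}\,\sv(\lambda)\,,\qquad \sv(\lambda)=[(t_3-1)\,T(\lambda,\lambda)]\,.
$$
Put $N=(1-\kappa)/M$ and $N'=(1-t_3^{-1})N$. Given variables $u_1,\dots,u_n$, define
$$
\cY(I;K_1,\dots,K_n)=\prod_j\big[Ne^{u_j}(\bar IK_j-1)\big]\,
\prod_{i<j}\big[N'e^{u_i-u_j}(K_i\bar K_j-1)\big]\,.
$$
Below, $I-1$ and the $K_j-1$ are divisible by $M$, so each bracket contains a character of rank $0$. This section is devoted to the following identity.

\begin{Theorem}\label{T4}
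Let $\lambda^1,\dots,\lambda^n$ be random partitions, independent of each other and of $\pi$. Then, as series in $q$,
\begin{equation}\label{loop}
\E\cY(I_\pi;K_{\lambda^1},\dots,K_{\lambda^n})
=\E\cY(1;\bar K_{\lambda^1},\dots,\bar K_{\lambda^n})\,.
\end{equation}
\end{Theorem}

\subsection{}

By localization, the symmetrized $\chi_y$-genera of the moduli spaces of framed sheaves of rank $R$ on the plane have the generating function
$$
Z(a_1,\dots,a_R)=\sum_{\mu^1,\dots,\mu^R}q^{\sum|\mu^i|}\,
\Big[(t_3-1)\sum_{i,j}e^{a_i-a_j}\,T(\mu^i,\mu^j)\Big]\,.
$$
It is clearly invariant under permutations and simultaneous shifts of the $a_i$. By \cite[Theorem 1.5]{AKL} and the identity displayed just before it, one also has
\begin{equation}\label{sym}
Z(a_1,\dots,a_R)=Z(-a_1,\dots,-a_R)\,.
\end{equation}
This is stated there in K-theory. The cohomological version follows by scaling all weights to zero.

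\subsection{}

We take $R=r+n$, write $b=r\ep s_3$, and specialize to
$$
a=\big(0,\ep s_3,\dots,(r-1)\ep s_3,\,u_1,\dots,u_n\big)\,.
$$
No denominator vanishes under this specialization.

\begin{Lemma}
Only the terms with $\mu^1\supset\mu^2\supset\dots\supset\mu^r$ survive.
\end{Lemma}

\begin{proof}
For $i<r$ the numerator contains $[T(\mu^i,\mu^{i+1})]$. Suppose $\mu\not\subset\lambda$, and take the first row in which $\mu$ is longer than $\lambda$. The last box of $\mu$ in that row has $a_\mu=0$ and $l_\lambda=-1$. By \eqref{armleg}, $[T(\lambda,\mu)]=0$.
\end{proof}

So the first $r$ diagrams are the layers of a plane partition $\pi$ of height at most $r$. We call the remaining ones $\lambda^1,\dots,\lambda^n$.

\begin{Lemma}
The corresponding term of $Z$ is $q^{|\pi|+\sum|\lambda^j|}$ times
\begin{equation}\label{term}
\sw(\pi)\prod_j\sv(\lambda^j)\;\cY(I_\pi;K_{\lambda^1},\dots,K_{\lambda^n})\,
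\Big[(1-\kappa)\,e^{-b}\Big(Q_\pi+\sum_je^{u_j}Q_{\lambda^j}\Big)\Big]\,.
\end{equation}
\end{Lemma}

\begin{proof}
We have
$$
\sum_{i\le r}e^{a_i}K_{\mu^i}=\frac{I_\pi-e^b}{1-t_3}\,,\qquad
\sum_{i\le r}e^{a_i}=\frac{1-e^b}{1-t_3}\,.
$$
Hence the pairs $i,j\le r$ contribute the character
$-\bar\sV_\pi+e^b\bar Q_\pi-\kappa e^{-b}Q_\pi$.
Its bracket is $\sw(\pi)\,[(1-\kappa)e^{-b}Q_\pi]$.

The pairs formed by $\lambda=\lambda^j$ and a layer of $\pi$ contribute $\bar\chi-\kappa\chi$, where
$$
\chi=e^{u_j}\,\frac{\bar I_\pi K_\lambda-1}{M}+e^{u_j-b}\,Q_\lambda\,.
$$
The two summands have ranks $-|\lambda|$ and $|\lambda|$. So the bracket is $[(1-\kappa)\chi]$.

Finally, $\lambda^i$ and $\lambda^j$ contribute two characters of rank $0$. Conjugate the one containing $e^{u_j-u_i}$ and use
$(1-t_3)/\bar M+(1-t_3^{-1})/M=N'$. This gives the remaining factor of $\cY$.
\end{proof}

\subsection{}

We can now prove Theorem \ref{T4}. Combining \eqref{sym} with a shift and a permutation, we see that the sum of the terms \eqref{term} is invariant under
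\begin{equation}\label{refl}
u_j\mapsto b-\ep s_3-u_j\,,\qquad j=1,\dots,n\,.
\end{equation}
Fix the power of $q$. For large $r$ the restriction on the height is vacuous, and $r$ enters only through a rational function of $b$, or of $e^b$ in K-theory. Therefore the invariance holds identically in $b$, and we may let $b\to+\infty$. For a character $\chi$ independent of $b$,
$$
[(1-\kappa)e^{\mp b}\chi]\to\gamma^{\pm\rk\chi}\,,
$$
where $\gamma=1$ in cohomology and $\gamma=\kappa^{1/2}$ in K-theory.

Before the substitution \eqref{refl}, the last factor of \eqref{term} tends to $\gamma^{|\pi|+\sum|\lambda^j|}$. After the substitution, the factors that depend on $b$ tend to the same power of $\gamma$. The other factors coming from $\cY$ and the last bracket are
$$
\prod_j\big[t_3^{-1}Ne^{-u_j}(1-K_{\lambda^j})\big]\,
\prod_{i<j}\big[N'e^{u_j-u_i}(K_{\lambda^i}\bar K_{\lambda^j}-1)\big]\,.
$$
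Since $\bar N=-N/t_3$ and $\bar N'=N'$, conjugation turns this into $\cY(1;\bar K_{\lambda^1},\dots,\bar K_{\lambda^n})$. Replace $q$ by $q/\gamma$ and divide by the total mass to obtain \eqref{loop}.

\section{Random partitions in an external field}\label{s4}

\subsection{}

Let $K=K_\lambda$ for a random partition $\lambda$. Note that $\la K,1\ra=1$ and $\la K,x\ra=0$. For a polynomial $f$ whose coefficients are formal variables, let $\mathbb E_f$ be the normalized expectation for the weight
$$
q^{|\lambda|}\,\sv(\lambda)\,\exp\frac{\la K,f\ra}{\ep s_1s_2}\,.
$$
Set
\begin{equation}\label{B}
B(\mu)=\frac{\Gamma(1-s_1\mu)\,\Gamma(1-s_2\mu)}{\Gamma(1+s_3\mu)\,\Gamma(1+s_4\mu)}=1+O(\mu^2)\,,
\end{equation}
so that $\Gh(\mu)=B(-\mu)/B(\mu)$. What we need about random partitions is the following.

\begin{Theorem}\label{T5}
Let $g,g_1,\dots,g_n$ be polynomials.

\textup{(a)} Each homogeneous component of $\Cum(\la K,g_1\ra,\dots,\la K,g_n\ra)$ is a polynomial in $s$ whose coefficients converge for $|q|<1$. For $q=e^{-\ep}$, its product with $\ep^{1-n}$ has a limit.

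\textup{(b)} Let $X$ be the inverse function of $x+f'(x)$. Then
$$
\lim\ \mathbb E_f\la K,g\ra=B(\partial_y)\,g(X(y))\,,
$$
evaluated at the solution $y$ of $B(\partial_y)X(y)=0$.
\end{Theorem}

The boundary of $\lambda$ behaves like a gas in local equilibrium. This will give (b) with some series $B$, which one exact computation then identifies.

\subsection{Reduction to independent variables}

\subsubsection{}

In K-theory, the sum
$$
\sum_\lambda q^{|\lambda|}\,\sv(\lambda)\prod_k\prod_{(i,j)\in\lambda}(1-z_k\,t_1^it_2^j)
$$
generates the Euler characteristics of a factorizable sequence of classes on the Hilbert schemes of $\C^2$. By the factorization lemma \cite[Section 5.3]{OkL}, it is the plethystic exponential of $F/M$, where $F$ is a series in $q$ and the $z_k$ with Laurent polynomials in the $t_i$ as coefficients.

Hence $s_1s_2$ times any cumulant of the variables $\la Q_\lambda,e^{kx}\ra$, $k\ge1$, is regular at $s=0$. In each degree the dependence on the $k$'s is polynomial, so the same holds for the variables $\la Q_\lambda,x^j\ra$. Now $\la K,g\ra-g(0)$ is $s_1s_2$ times a combination of these with polynomial coefficients. This proves the polynomiality in (a). The cohomological case is the component of lowest degree.

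\subsubsection{}

A homogeneous polynomial of given degree is determined by finitely many Taylor coefficients at any one point. So we may set
$$
s_1=1\,,\qquad s_2=\sigma-1\,,
$$
and prove the rest of Theorem \ref{T5} for each Taylor coefficient in $\sigma$ and $s_3$.

At $\sigma=s_3=0$ we have $\sv=1$. In each degree, the Taylor coefficients of $\sv(\lambda)$ and $\la K,g\ra$ grow at most polynomially in $|\lambda|$. This gives the convergence for $|q|<1$.

\subsubsection{}

Let $\eta_n\in\{0,1\}$, $n\in\Z+\frac12$, be independent with means $1/(1+e^{\ep n})$. Such a sequence defines a partition, whose boxes are the pairs $m<n$ with $\eta_m=0$ and $\eta_n=1$. The coordinate $i$ of this box is the number of zeros to the left of $m$, and $j$ is the number of ones to the right of $n$. Its arm and leg count the zeros and ones in between, and its hook length is $h=n-m$. By the usual proof of the triple product identity, this partition has law proportional to $q^{|\lambda|}$.

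A \emph{word} $\omega$ will be a string of zeros and ones that begins with $0$ and ends with $1$. Let $d=|\omega|$ be its length. Let $\mathbf 1_\omega(n_1,\dots,n_d)$ be the indicator that $\eta$ reads $\omega$ at the sites $n_1<\dots<n_d$. Summing over all such tuples, define
$$
O_\omega=\ep^d\sum\mathbf 1_\omega\,,\qquad
L_{\omega,p}=\sum(n_d-n_1)^{-p}\,\mathbf 1_\omega\,,\quad p\ge d\,.
$$
The sum $\sum_\square\binom ia\binom jb$ counts the occurrences of the word $0^{a+1}1^{b+1}$. Therefore $\la K,g\ra-g(0)$ is a combination of the $O_\omega$ with coefficients polynomial in $\ep$.

By \eqref{armleg},
$$
\log\sv(\lambda)=\sum_\square\big\la(t_3-1)(1-t_4)\,e^{\ep(h-\sigma l)},\,\ell\,\big\ra\,,
$$
where $h$ and $l$ are the hook and leg lengths. In cohomology, each Taylor coefficient of the summand is a combination of terms $l^ah^{-p}$ with $p\ge a+2$. So the Taylor coefficients of $\log\sv$ are combinations of the $L_{\omega,p}$.

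In K-theory, the summand has an additional term in each degree $2k>0$. It is $\ep^{2k}$ times a polynomial of degree at most $2k-2$ in the arm and the leg. Its sum over $\lambda$ is a combination of the $O_\omega$ with coefficients polynomial in $\ep$.

\subsection{Local equilibrium}

In the next two lemmas, the law of $\eta$ is multiplied by the cohomological weight $\sv$. All statements refer to one Taylor coefficient at a time.

\begin{Lemma}\label{Lloc}
For $k\ge1$ there is a summable function $\beta$ on $\Z^{k-1}$, independent of $\ep$, such that
$$
\big|\,\Cum(\eta_{n_1},\dots,\eta_{n_k})-\delta_{k,1}\mathbf 1_{n_1<0}\big|
\le\beta(n_2-n_1,\dots,n_k-n_1)\,e^{-\ep\max|n_i|}\,.
$$
The cumulant has a limit when $\ep\to0$, $\ep n_1\to\tau$, and the differences $n_i-n_1$ are fixed. Denote this limit by $\rho_0(\tau)$ for $k=1$. For any $k$, the sum of the limits over all differences is $(-\partial_\tau)^{k-1}\rho_0(\tau)$.
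\end{Lemma}

\begin{proof}
A Taylor coefficient is a finite combination of cumulants, for the independent law, of $\eta_{n_1},\dots,\eta_{n_k}$ and $r\ge0$ sums $L_{\omega,p}$. Expand these sums into indicators. A term vanishes unless the supports of its $k+r$ arguments form a connected family.

There are $O(h^{d-2})$ increasing $d$-tuples of diameter $h$ through a given site, and each has a coefficient at most $h^{-d}$. Since $\sum h^{-2}$ converges, the coefficients of all connected families containing $n_1$ have a finite sum. This provides $\beta$.

A cumulant of variables with values in $[0,1]$ is bounded by a constant times the least of their means. If $k+r\ge2$, we may replace any $\eta_{n_i}$ by $1-\eta_{n_i}$ at the cost of a sign. This provides the exponential factor. The case $k=1$, $r=0$ is clear.

By dominated convergence, the limit is the same sum computed for independent variables with the common mean $1/(1+e^\tau)$. For these, applying $-\partial_\tau$ to a cumulant inserts the new argument $\sum_n\eta_n$. The sums converge uniformly in $\tau$, and the last claim follows.
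\end{proof}

For a function $\rho(\tau)$, define $O_\omega[\rho]$ as an integral over $\tau_1<\dots<\tau_d$. The integrand has a factor $\rho(\tau_i)$ for each letter $1$ and a factor $1-\rho(\tau_i)$ for each letter $0$. We extend this notation by linearity.

\begin{Lemma}\label{Ltree}
The limit of $\ep^{1-n}\,\Cum(O_{\omega_1},\dots,O_{\omega_n})$ exists. If $H$ is a combination of the $O_\omega$ whose coefficients are formal variables, then
$$
\lim\frac{\E O_\omega\,e^{H/\ep}}{\E e^{H/\ep}}=O_\omega[\rho]\,,
$$
where $\rho$ is the unique formal solution of
\begin{equation}\label{mf}
\rho(\tau)=\rho_0\Big(\tau-\frac{\delta H[\rho]}{\delta\rho(\tau)}\Big)\,.
\end{equation}
\end{Lemma}

\begin{proof}
Each indicator is a product of letters $\eta$ or $1-\eta$. By the Leonov--Shiryaev formula \cite{LS}, a cumulant of such products is a sum over partitions of the letters into blocks, each block contributing its own cumulant. The sum is restricted by the condition that a certain graph be connected. The vertices of this graph are the words and the blocks, and its edges are the letters. If it has $\mathsf g$ independent cycles, the number of blocks is $\sum|\omega_i|-n+1-\mathsf g$.

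Consider the site $n_*$ farthest from the origin. If it is negative, it carries the first letter of a word, which is $0$. If it is positive, it carries a last letter, which is $1$. In both cases its block contributes a factor $e^{-\ep|n_*|}$, by Lemma \ref{Lloc}. By the same lemma, summing over the sites then costs $O(\ep^{-1})$ per block. So the term is $O(\ep^{n-1+\mathsf g})$.

For a tree, the letters of each word lie in distinct blocks. Dominated convergence turns the sum into an integral with one variable $\tau$ per block, subject to the order of the letters in each word. A block of size $1$ gives $\rho_0$ or $1-\rho_0$. A block of size $k\ge2$ gives $(-\partial_\tau)^{k-1}\rho_0$, with a minus sign for each letter $0$. This proves the first claim.

For the second, root the trees at $O_\omega$. Let $\rho(\tau)$ be the sum of everything that can hang from a letter $1$ placed at $\tau$. For a letter $0$ this sum is $1-\rho(\tau)$. A word hanging from a block at $\tau$ contributes $\delta H/\delta\rho(\tau)$. Hence
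$$
\rho=\sum_{k\ge1}\frac{1}{(k-1)!}\Big(\frac{\delta H}{\delta\rho}\Big)^{k-1}(-\partial_\tau)^{k-1}\rho_0\,,
$$
which is \eqref{mf}.
\end{proof}

This proves Theorem \ref{T5}(a) in cohomology. In K-theory, each additional term of $\log\sv$ inserts one more $O_\omega$ into the cumulant, and so one more factor of $\ep$. Thus (a) holds there too, and \emph{the limits are the same in the two cases}.

\subsection{Solution of the equilibrium equation}

Given $\rho$, put
$$
i(\tau)=\int_{-\infty}^\tau(1-\rho)\,,\qquad j(\tau)=\int_\tau^\infty\rho\,,\qquad x(\tau)=s_1i(\tau)+s_2j(\tau)\,.
$$
Then $x'=\theta(\rho)$, where $\theta(\rho)=s_1(1-\rho)-s_2\rho=1-\sigma\rho$ is an invertible series. Dropping the terms with extra powers of $\ep$, we have
\begin{equation}\label{Kg}
\la K,g\ra[\rho]=g(0)-s_1s_2\iint_{\tau<\tau'}g''\big(s_1i(\tau)+s_2j(\tau')\big)\,(1-\rho(\tau))\,\rho(\tau')\,d\tau\,d\tau'\,.
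\end{equation}
For the solution of \eqref{mf}, each coefficient of $\rho-\mathbf 1_{\tau<0}$ decays exponentially, together with its derivatives. So all integrals below converge.

Integrating over $\tau$ in \eqref{Kg} gives $g(0)-s_2\int\big(g'(x)-g'(s_2j)\big)\rho\,d\tau'$. Set $\nu(\rho)=s_1(1-\rho)/\theta(\rho)$, so that $-s_2\rho\,d\tau=(1-\nu)\,dx$. When we integrate by parts, the boundary terms and $g(0)$ cancel, and we get
\begin{equation}\label{Knu}
\la K,g\ra[\rho]=\int g(x(\tau))\;d\nu(\rho(\tau))\,.
\end{equation}

Now take $H=\la K,f\ra/s_1s_2$. Up to a constant, $H[\rho]$ is the integral of $-f''(s_1i+s_2j)$ over the region under the curve $(i(\tau),j(\tau))$. Its variation is therefore $-\int f''(x)\,(\delta j\,di-\delta i\,dj)$. This means that
$$
\frac{\delta H}{\delta\rho(\tau)}=-\int_{-\infty}^\tau f''(x)\,(1-\rho)+\int_\tau^\infty f''(x)\,\rho\,.
$$
This identity is polynomial in $\rho$, so it holds for formal $\rho$ too. Consequently $\xi=\tau-\delta H/\delta\rho(\tau)$ satisfies $\xi'=1+f''(x)$.

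Let $x_0$ be the function $x$ constructed from $\rho_0$. Equation \eqref{mf} says that $\rho=\rho_0(\xi)$, whence
$$
(1+f''(x))\,dx=\theta(\rho_0(\xi))\,d\xi=dx_0(\xi)\,.
$$
Thus $x=X(y+x_0(\xi))$ for some constant $y$. Changing the variable from $\tau$ to $\xi$ in \eqref{Knu}, we find
$$
\lim\ \mathbb E_f\la K,g\ra=\int g\big(X(y+x_0(\xi))\big)\,d\nu(\rho_0(\xi))=\tilde B(\partial_y)\,g(X(y))\,,
$$
where
$$
\tilde B(\mu)=\sum_k\frac{\mu^k}{k!}\,\lim\E\la K,x^k\ra\,.
$$
The identity $\la K,x\ra=0$ gives $\tilde B(\partial_y)X(y)=0$, which determines $y$.

\subsection{An exact average}

It remains to show that $\tilde B=B$. We claim that in K-theory
\begin{equation}\label{EK}
\E K_\lambda=\frac{(q/t_3)_\infty\,(q/t_4)_\infty}{(qt_1)_\infty\,(qt_2)_\infty}\,,
\qquad (x)_\infty=\prod_{n\ge0}(1-xq^n)\,.
\end{equation}
Let $a_k$ denote the result of raising all variables in $a$ to the $k$-th power, and put $\Exp a=\exp\sum a_k/k$. On symmetric functions, consider the operators
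$$
U(a,b)=\exp\Big(\sum_k\frac{a_k\,p_k}{k}\Big)\exp\Big(\sum_kb_k\frac{\partial}{\partial p_k}\Big)\,.
$$
They satisfy
$$
U(a,b)\,U(a',b')=\Exp(a'b)\;U(a+a',b+b')\,,\qquad
\tr q^{\deg}U(a,b)=\frac1{(q)_\infty}\Exp\frac{q\,ab}{1-q}\,.
$$
We use two facts about the basis of modified Macdonald polynomials with parameters $t_1,t_2$. First, the constant term in $z$ of $U(-z,M/z)$ is diagonal, with eigenvalues $K_\lambda$, see \cite{GHT}. Second, the diagonal matrix elements of
$$
U\big((t_3^{-1}-1)/M,\ 1-t_4^{-1}\big)
$$
are $\sv(\lambda)$. This is \cite[Corollary 1]{CNO} with $m=t_4^{-1}$, the normalization being checked on the one-box diagram.

Taking the trace of the product, we see that $\E K_\lambda$ is the constant term in $z$ of
$$
\frac{(q)_\infty(qt_1t_2)_\infty}{(qt_1)_\infty(qt_2)_\infty}\cdot
\frac{(z)_\infty}{(z/t_4)_\infty}\cdot\frac{(q/z)_\infty}{(q/t_3z)_\infty}\,.
$$
By the $q$-binomial theorem and the $q$-Gauss sum, the product of the last two fractions has the constant term
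$$
{}_2\phi_1(t_3,t_4;q;q,qt_1t_2)=\frac{(q/t_3)_\infty(q/t_4)_\infty}{(q)_\infty(qt_1t_2)_\infty}\,.
$$
This proves \eqref{EK}.

For $q=e^{-\ep}$ we have $t_a=q^{-s_a}$. Since $\sum s_a=0$, the right side of \eqref{EK} is then $B(1)$ with each $\Gamma$ replaced by $\Gamma_q$. It tends to $B(1)$ uniformly near $s=0$, and hence in each degree. The left side is $\E\la K,e^x\ra$, which tends to $\tilde B(1)$ in each degree. In both $B$ and $\tilde B$ the coefficient of $\mu^k$ has degree $k$. So $\tilde B=B$, and Theorem \ref{T5} is proved.

\section{Solution of the loop equation}\label{s5}

\subsection{Graphs}

Fix $u_1>\dots>u_n>0$ and write $m^{(j)}_l=\la K_{\lambda^j},x^l\ra$. For a character $\chi$ of rank $0$ in the $t_a$ we have $\log[e^u\chi]=\la\chi,\ell(u+\cdot\,)\ra$. Multiplication of $\chi$ by $t_a$ acts here as $e^{\ep s_a\partial_u}$. Therefore
\begin{multline}\label{logY}
\log\cY=\frac{s_4}{\ep s_1s_2}\sum_jR(\ep\partial_{u_j})\sum_{k+l\ge2}\frac{(-1)^k}{k!\,l!}\,m_k\,m^{(j)}_l\,\ell^{(k+l-1)}(u_j)\\
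+\frac{s_3s_4}{s_1s_2}\sum_{i<j}R'(\ep\partial_{u_i})\sum_{k+l\ge2}\frac{(-1)^l}{k!\,l!}\,m^{(i)}_k\,m^{(j)}_l\,\ell^{(k+l)}(u_i-u_j)\,,
\end{multline}
where $R(z)$ and $R'(z)$ are power series in the $s_az$ with constant term $1$. Every term has positive degree.

By \cite{LS}, $\log\E\cY$ is a sum over connected graphs. An edge is a term of \eqref{logY}, and its two ends carry the two random factors of that term. A vertex contributes the joint cumulant of the factors that meet there. By independence, a vertex involves only $\pi$ or only one $\lambda^j$. We call it \emph{black} in the first case and \emph{white of type $j$} in the second. In each degree there are finitely many graphs.

The right side of \eqref{loop} has the same expansion, with $m_k$ replaced by $\delta_{k,0}$ and $m_l^{(j)}$ by $(-1)^lm^{(j)}_l$. Take the logarithm of \eqref{loop} for every subset of $\{u_1,\dots,u_n\}$ and form the alternating sum. This retains, on both sides, the graphs in which all $n$ types occur. We call the resulting identity $(\mathrm L_n)$.

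By Theorem \ref{T5}, a white vertex of valence $d$ has order $\ep^{d-1}$. Suppose that the black vertices of a graph have the order $\ep^{2d-2}$ claimed in Theorem \ref{T1}. An edge from a black to a white vertex carries $\ep^{-1}$. If there are $e$ edges, $v_\bullet$ black vertices, and $v_\circ$ white vertices, the exponent of $\ep$ is then
\begin{equation}\label{order}
2e-2v_\bullet-v_\circ=2\mathsf g-2+v_\circ\ \ge\ n-2\,,
\end{equation}
where $\mathsf g$ is the number of independent cycles. Equality holds exactly for trees with one white vertex of each type.

\subsection{The order of the cumulants}

We prove Theorem \ref{T1}. A black vertex vanishes unless all its variables are $m_k$ with $k\ge3$, or it is a leaf carrying $m_0=1$. In the first case, define the \emph{level} of the degree $d$ component of an $n$-fold cumulant to be $\delta=d-n$. Note that $\delta\ge2n$. We use induction on $\delta$ and, for fixed $\delta$, descending induction on $n$.

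Consider the part of degree $\delta$ in $(\mathrm L_n)$. The prefactor $s_4/s_1s_2$ has degree $-1$. For an edge ending in $m_k$, $k\ge3$, this is accounted for in the level. An edge ending in $m_0$ has $l\ge2$ at its other end. Hence the degree of any term is at least the sum of the levels of its black vertices. The inequality is strict if some $m^{(j)}_l$ with $l\ge2$ occurs, or a nonconstant term of $R$.

So a cumulant of level $\delta$ occurs only at the center of a star whose leaves all carry $m_0^{(j)}$. Such a star has at least $n$ edges. Those with exactly $n$ edges add up to the degree $\delta$ part of
\begin{equation}\label{star}
\Big(\frac{s_4}{\ep s_1s_2}\Big)^n\sum_{k_j\ge3}\Cum(m_{k_1},\dots,m_{k_n})\prod_j\frac{(-1)^{k_j}}{k_j!}\,\ell^{(k_j-1)}(u_j)\,.
\end{equation}
All other terms are covered by the inductive hypothesis and Theorem \ref{T5}. They converge for $|q|<1$, and by \eqref{order} their sum is $\ep^{n-2}$ times a quantity that has a limit.

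Finitely many functions $\prod\ell^{(k_j-1)}(u_j)$ occur in \eqref{star} in degree $\delta$, and they are linearly independent. We can therefore solve for the $n$-fold cumulants of level $\delta$. They converge for $|q|<1$ and have the required asymptotics.

This argument introduces no denominators other than powers of $s_1s_2s_4$. In particular there is no pole along $s_3=0$. By symmetry there is none along $s_1=0$ or $s_2=0$. There is none along $s_4=0$ because $\sw(\pi)$ has none. So these cumulants are polynomials in $s$, and the induction is complete.

\subsection{The limit shape}

Take $n=1$. By \eqref{order}, the leading graphs have one white vertex, and all their black vertices are leaves. Summing them amounts to replacing each $m_k$ in \eqref{logY} by its limiting mean.

Let $\Lambda$ be a primitive of $\ell$ and put $f=s_4(\Lambda+\lim\E\Psi)$. Then $x+f'(x)=x-c\,G(x)$, and its inverse is the function $X$ of Theorem \ref{T2}. The logarithm of the left side of \eqref{loop}, multiplied by $\ep s_1s_2$, tends to
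$$
\Phi(u)=\lim\ \ep s_1s_2\log\E\exp\frac{\la K,f(u+\cdot\,)\ra}{\ep s_1s_2}\ -\ s_4\Lambda(u)\,.
$$
The Taylor coefficients of $f$ at $u$ have positive degree, so they may be substituted for the formal variables in Theorem \ref{T5}(b). After a shift of $y$ by $u$, this gives
\begin{equation}\label{shift}
\lim\ \mathbb E_{f(u+\cdot)}\la K,g(u+\cdot\,)\ra=B(\partial_y)\,g(X(y))\,,\qquad u=B(\partial_y)X(y)\,.
\end{equation}
Take $g(x)=x+f'(x)$. Since $B(\partial_y)\,y=y$ and $\la K,u+\cdot\,\ra=u$, we obtain
$$
\Phi'(u)=y-u-s_4\,\ell(u)\,,\qquad u=B(\partial_y)X(y)\,.
$$
On the right side of \eqref{loop}, $G$ is replaced by $\ell$ and $K$ by $\bar K$. The latter amounts to $s\mapsto-s$ in Theorem \ref{T5}, a change that preserves $\sv(\lambda)$ and $s_1s_2$. So the same formula for $\Phi'$ holds with $u=B(-\partial_y)X_0(y)$.

The two functions $y(u)$ must coincide, and hence so do their inverses:
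\begin{equation}\label{BB}
B(\partial_y)\,X=B(-\partial_y)\,X_0\,.
\end{equation}
This is Theorem \ref{T2}.

\subsection{The covariance}

Take $n=2$. The leading graphs in $(\mathrm L_2)$ are trees with two white vertices. These are joined either by an edge or through a bivalent black vertex. All other black vertices are leaves, and summing over them produces the expectation \eqref{shift} at each white vertex.

By \eqref{BB}, the relation between $u_j$ and $y_j$ is the same on both sides. Write $B_j^\pm=B(\pm\partial_{y_j})$. The terms $\ell(u_1-u_2)$, which are omitted from \eqref{logY}, may be added to both sides. The limit of $(\mathrm L_2)$ then reads
\begin{multline*}
B_1^+B_2^+\Big(\frac{s_4^2}{s_1^2s_2^2}\,S\big(X(y_1),X(y_2)\big)+\frac{s_3s_4}{s_1s_2}\,\ell\big(X(y_1)-X(y_2)\big)\Big)\\
=\frac{s_3s_4}{s_1s_2}\,B_1^-B_2^-\,\ell\big(X_0(y_1)-X_0(y_2)\big)\,.
\end{multline*}
Applying $(B_1^+B_2^+)^{-1}$ and recalling that $s_4=-c$, we obtain Theorem \ref{T3}.

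\subsection{}

The loop equation also gives exact formulas. In K-theory, take $n=1$ and compare the coefficients of $e^{-u}$ in \eqref{loop} as $u\to+\infty$. This gives $\E I_\pi\cdot\E\bar K_\lambda=\E K_\lambda$, where $\lambda$ now has the parameter $\tilde q=q\kappa^{1/2}$. By \eqref{EK},
\begin{equation}\label{EI}
\E I_\pi=\prod_{a=1}^4\prod_{n\ge1}\frac{1-\tilde q^{\,n}/t_a}{1-\tilde q^{\,n}\,t_a}\,.
\end{equation}
This is a $q$-analog of the Gamma class in \eqref{main}.

\section{Outlook}\label{s6}

\subsection{}

The next problem is to allow legs and to glue the vertices into an arbitrary toric three-fold. The variables $y$ and $X$ make the limit shape a linear object, and one may hope that they continue to do so. My guess, which I have not proved, is that $\Gh(\mu)$ is then multiplied by the restriction of Givental's $J$-function to the fixed point, with $\mu$ inverse to the loop parameter. That would extend the link between limit shapes and mirrors discussed in \cite{Ok} to three-folds such as $\mathbf P^3$.

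\subsection{}

We used only the trees in the expansion of \eqref{loop}. The other graphs, together with the corrections to Theorem \ref{T5}, govern the higher orders in $\ep$. Formula \eqref{EI} suggests that these too may have a closed description, in terms of a quantization of the map $X_0\mapsto X$.

\subsection{}

The operator $\Gh$ is symmetric in all four weights. The fourth one is singled out only by the coefficient $c$ in the definition of $X_0$. It is natural to expect that \eqref{main}, with this coefficient made a free parameter, describes the equivariant measure on solid partitions.

\end{document}
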